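# Smooth transonic flow through de Laval nozzles with curved throats

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any smooth nozzle, in any dimension, that is fed by a straight pipe and whose cross-sectional area has a unique nondegenerate global minimum. We prove that if the nozzle is stretched enough along its axis, it carries a smooth steady Euler flow that accelerates from subsonic to supersonic speed. No symmetry or external force is assumed. The irrotational flow is unique in a natural class, has a complete asymptotic expansion, and persists under smooth perturbations of the wall. We also construct such flows with nonzero vorticity, which answers a question of Weng and Xin.

## 1. Introduction

We study the steady isentropic Euler equations, with $\gamma>1$:
$$
\operatorname{div}(\rho u)=0,\qquad \rho\,(u\cdot\nabla)u+\nabla(\rho^\gamma/\gamma)=0,\qquad u\ \text{tangent to the wall}. \tag{1.1}
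$$
The classical de Laval nozzle problem asks for a smooth subsonic-to-supersonic solution in a *prescribed* converging–diverging nozzle. Such a flow is said to be of Meyer type.

### Previous results

- The classical special solutions (see Bers [1]) do not allow the wall to be prescribed. For prescribed walls there are the formal expansions of Sauer [10], Hall [3] and Kliegel–Quan [5].
- Kuz'min [6, 7] solved two-dimensional perturbation problems around an accelerating flow that is assumed to be given.
- To our knowledge, the best existence theorem for a prescribed nozzle is that of Wang and Xin [12]. It treats irrotational flow in symmetric planar nozzles $|y|<f(x)$ with a very flat throat, $f''(x)=o(x^2)$. The acceleration vanishes on the sonic line.
- Positive acceleration has been obtained in models that replace the curved wall by a Riemannian metric (Yuan–He [17]) or by an area factor (Weng–Xin [13]). It has also been obtained in straight cylinders with an external force, for irrotational flows (Weng–Zhou [16], Weng–Xin [14]) and for Beltrami flows [14].
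- Weng and Yang [15] recently treated rotational spiral flows in an annular cylinder. Their paper includes a current survey.

Two questions are left open in this work. Weng and Xin [13, §1.1] ask:

> Do there exist smooth transonic flows of Meyer type in De Laval nozzles with nonzero vorticity and positive acceleration at the set of sonic points near the throat of the nozzle?

They answer this for their model equations, but not for (1.1).

The second question concerns *nonexceptional* sonic points, where the velocity is not normal to the sonic surface. Wang and Xin [12] show that flows with such points are unstable under $C^1$-small changes of the wall. They note that it is unknown what happens for perturbations that are small in smoother norms.

### Setting

Let $n\ge2$ and $\ell>0$. Let $\Sigma\subset\mathbb R^{n-1}$ be a bounded connected smooth domain. Let $\Theta:(-\infty,\ell]\times\overline\Sigma\to\mathbb R^{n-1}$ be smooth, with each $\Theta(x,\cdot)$ an embedding and $\Theta(x,z)=z$ for $x\le-1$. Put $\Sigma_x=\Theta(x,\Sigma)$ and $A(x)=|\Sigma_x|$. Our only further hypothesis is
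$$
A(x)>A(0)\ \text{ for }x\ne0,\qquad A''(0)>0. \tag{1.2}
$$
Let $\Omega=\{(x,y):x<\ell,\ y\in\Sigma_x\}$. The physical nozzle is
$$\Omega_\epsilon=\{(x,\epsilon y):(x,y)\in\Omega\}.$$
By scale invariance, this is equivalent to stretching $\Omega$ along its axis by $1/\epsilon$. The variation of the area need not be small.

We regard flows in $\Omega_\epsilon$ as functions of $(x,y)\in\Omega$ and take $C^k$ norms in these variables. Vectors are written $u=(u^0,u')$, and $e_0=(1,0)$.

The Bernoulli function is $B=\frac12|u|^2+\frac{\rho^{\gamma-1}-1}{\gamma-1}$. Thus $\rho=\varrho(|u|^2-2B)$, where $\varrho(t)=(1-\frac{\gamma-1}2t)^{1/(\gamma-1)}$. A *potential flow* is a solution with $u=\nabla\varphi$ and $B=0$. It is sonic where $|u|=c_*:=\sqrt{2/(\gamma+1)}$.

The function $J(U)=U\varrho(U^2)$ has its maximum $J_*$ at $c_*$, and
$$J(U)=J_*\big(1-\tfrac{\gamma+1}2(U/c_*-1)^2+O(|U-c_*|^3)\big). \tag{1.3}$$
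Hence $\Psi(U)=\operatorname{sgn}(U-c_*)\sqrt{1-J(U)/J_*}$ is a diffeomorphism from $(0,\sqrt{2/(\gamma-1)})$ onto $(-1,1)$. The quasi-one-dimensional flow $U_0$ is defined by
$$\Psi(U_0(x))=\operatorname{sgn}(x)\sqrt{1-A(0)/A(x)}.$$
It is smooth and satisfies $AJ(U_0)=A(0)J_*$. Moreover $U_0'(0)=c_*\alpha$, where $\alpha=\sqrt{A''(0)/((\gamma+1)A(0))}$.

We call a solution an *accelerating Meyer flow* if its sonic set is a graph $x=\xi(z)$ over $\overline\Sigma$, it is subsonic before this graph and supersonic after it, and $u\cdot\nabla|u|>0$ on it.

### New results

**Theorem 1.** Assume (1.2). There is $\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, the nozzle $\Omega_\epsilon$ carries a potential flow $u_\epsilon\in C^\infty(\overline\Omega)$ that is an accelerating Meyer flow. It tends to a uniform subsonic flow as $x\to-\infty$, and it has the following properties.

**(a) Asymptotics.** For all $k,N$, we have $\|u_\epsilon-u^N\|_{C^k}=O(\epsilon^{2N+2})$ as $\epsilon\to0$, where $u^N$ is constructed in §2.

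**(b) Uniqueness.** For every $D$ there is $\epsilon(D)>0$ such that the following holds for $\epsilon<\epsilon(D)$. Suppose a potential flow has $\|u\|_{C^2}\le D$, $\rho\ge1/D$ and positive mass flux, and is subsonic on $x=-1$ and supersonic on $x=\ell$. Then $u=u_\epsilon$.

**(c) Stability.** There is $k_0=k_0(n)$ with the following property. Fix $\epsilon<\epsilon_0$. Let $\tilde\Theta$ be smooth, equal to $z$ for $x\le-1$, and sufficiently close to $\Theta$ in $C^{k_0}$. Then the corresponding nozzle carries a $C^\infty$ potential flow that is an accelerating Meyer flow. As a function of $(x,z)$, it tends to $u_\epsilon$ in $C^2$ as $\tilde\Theta\to\Theta$ in $C^{k_0}$.

**Theorem 2.** Fix $\epsilon<\epsilon_0$, an integer $k\ge1$, and $\beta=(\beta_0,\beta')\in C^\infty(\overline\Sigma;\mathbb R^n)$. For all sufficiently small $|\eta|$, the system (1.1) has a $C^k$ accelerating Meyer flow in $\overline{\Omega_\epsilon}\cap\{x\ge-1\}$ such that, on the inlet $x=-1$,
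$$B=\eta\beta_0,\qquad u'-\eta\beta'\ \text{ is a tangential gradient}.$$
If $\eta\neq0$ and $\beta_0$ has no critical point, the vorticity vanishes nowhere.

Let $\nu$ be the outer normal of $\partial\Sigma_x$, and let $V$ be the normal velocity of $\partial\Sigma_x$ as $x$ varies. Define $h$ on each section by
$$\Delta_yh=A'/A,\qquad \partial_\nu h=V,\qquad \textstyle\int_{\Sigma_x}h=0 .$$
The discharge coefficient is $C_d=(J_*A(0))^{-1}\int_{\Sigma_0}\rho u_\epsilon^0\,dy$. We write $\operatorname{av}$ for the average over $\Sigma_0$.

**Corollary 3.** We have $C_d=1-\frac12\epsilon^2\operatorname{av}|\nabla_yh|^2+O(\epsilon^4)$. If $V=0$ at the throat, put $W=\partial_xh(0,\cdot)$. Then
$$C_d=1-\tfrac{\gamma+1}{2}\,\epsilon^4\operatorname{av}(W^2)+O(\epsilon^6),$$
and the sonic surface is $x=-\epsilon^2W/\alpha+O(\epsilon^4)$. Its points with $|\nabla W|\ge C\epsilon^2$ are nonexceptional.

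For symmetric planar nozzles and round nozzles, this proves the leading terms of Hall's formal series:
$$C_d=1-\frac{\gamma+1}{90R^2}+O(R^{-3})\quad(n=2),\qquad C_d=1-\frac{\gamma+1}{96R^2}+O(R^{-3})\quad(n=3).$$
Here $R$ is the radius of curvature of the wall at the throat, divided by the throat radius.

Theorem 2 answers the question of Weng and Xin for the Euler equations themselves. Theorem 1(c) shows that, for our flows, the instability of [12] disappears in sufficiently smooth norms. We do not treat nozzles that are not slender, and we claim no uniqueness in Theorem 2.

### Method

We use the key idea of Weng–Zhou [16], which goes back to [2, 7, 13]. Positive acceleration makes a streamwise multiplier coercive, and streamwise differentiation improves the coercivity. The exit is removed by continuing the equation beyond it with damping.

A real nozzle requires three additions.

1. A zeroth-order term in the multiplier absorbs the deformation of the cross-sections.
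2. The mass flux is an unknown, determined by one scalar condition.
3. The linear estimate is uniform in $\epsilon$ and loses only a *streamwise* derivative. Transport along streamlines regains exactly that derivative, which allows vorticity.

We freely use Sobolev embedding, interpolation of $C^k$ and $H^k$ norms, and the standard tame estimates for products, compositions and flows [4].

## 2. Approximate solutions

We seek a formal potential $\int U\,dx+\epsilon^2w$, where
$$U=\sum\epsilon^{2j}U_j(x),\qquad w=\sum\epsilon^{2j}w_j(x,y),\qquad \textstyle\int_{\Sigma_x}w_j=0.$$
Its velocity is $u=(U+\epsilon^2w_x,\ \epsilon\nabla_yw)$. Write $\varrho(|u|^2)u=\sum\epsilon^{2j}(I_j,\epsilon H_j)$. We require
$$
\int_{\Sigma_x}I_j\,dy=m_j\ \text{ (a constant)},\qquad \operatorname{div}_yH_j=-\partial_xI_j,\qquad H_j\cdot\nu=VI_j. \tag{2.1}
$$

We have $I_0=J(U_0)$, so the first condition holds for $j=0$. For $j\ge1$, we have $I_j=J'(U_0)U_j+R_j$, where $R_j$ involves only the $U_i,w_i$ with $i<j$. The only zero of $J'(U_0)$ is a simple zero at $x=0$. Taking $m_j=\int_{\Sigma_0}R_j$ therefore determines a smooth $U_j$.

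Next, $H_j$ equals $\varrho(U_0^2)\nabla_yw_j$ plus terms already determined. So the last two conditions form a Neumann problem for $w_j$. It is solvable because
$$\int_{\Sigma_x}\partial_xI_j+\int_{\partial\Sigma_x}VI_j=\frac d{dx}\int_{\Sigma_x}I_j=0,$$
and its solution is smooth in $(x,y)$. In particular $w_0=U_0h$. By induction, $U_j$ is constant and $w_j=0$ for $x\le-1$.

Let $u^N$ be the velocity obtained by keeping the terms with $j\le N$. By (2.1), the field $\sum_{j\le N}\epsilon^{2j}(I_j,\epsilon H_j)$ is divergence free in $\Omega_\epsilon$ and tangent to the wall. It differs from $\varrho(|u^N|^2)u^N$ by $O(\epsilon^{2N+2})$ in every $C^k$. For $x\le-1$, the difference is a constant multiple of $e_0$.

The vector field $\partial_x+\nabla_yh\cdot\nabla_y$ is tangent to the wall of $\Omega$. Reparametrizing by its flow, we assume from now on that
$$\Theta_x=\nabla_yh(x,\Theta). \tag{2.2}$$

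## 3. Reduction to a cylinder

Let $X$ be an increasing diffeomorphism of $\mathbb R$ with $X(0)=0$, to be chosen below, and let $L=X^{-1}(\ell)$. Parametrize $\Omega_\epsilon$ by
$$(s,z)\mapsto(X(s),\epsilon\Theta(X(s),z)),\qquad (s,z)\in\mathcal D=(-\infty,L)\times\Sigma.$$
Normalize the measure of $\Sigma$ to be $1$. Write $\partial=\partial_s$ and $\nabla_\epsilon=(\partial,\epsilon^{-1}\nabla_z)$.

A *gradient field* is a field $P=\nabla_\epsilon\psi$. It has a unique decomposition
$$P=q(s)e_0+\nabla_\epsilon v,\qquad \textstyle\int_\Sigma v\,dz=0.$$
On each section, Poincaré's inequality and orthogonality give
$$\|v\|_{L^2(\Sigma)}\le C\epsilon\|P\|_{L^2(\Sigma)},\qquad \|P^0\|_{L^2(\Sigma)}^2=q^2+\|\partial v\|^2_{L^2(\Sigma)}. \tag{3.1}$$

We write $F\sim0$ if $\int_{\mathcal D}F\cdot\nabla_\epsilon w=0$ for all $w\in C_c^\infty((-\infty,L)\times\overline\Sigma)$. This says that $F$ is divergence free and tangent to the wall. Its *flux* $\int_\Sigma F^0dz$ is then independent of $s$. We write $F\sim G$ if $F-G\sim0$. Note that $e_0\sim0$.

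By the chain rule, potential flows correspond to gradient fields with $\mathcal A(P)\sim0$, where
$$
\mathsf M=\begin{pmatrix}X'&0\\ \epsilon X'\Theta_x&\Theta_z\end{pmatrix},\qquad u=\mathsf M^{-T}P,\qquad \mathcal A(P)=\varrho(|u|^2)\det\mathsf M\;\mathsf M^{-1}u .
$$
The matrix $D\mathcal A(P)$ is symmetric. At $\epsilon=0$ and $u=U_0e_0$, it equals $\mathbf a_0=\operatorname{diag}(a/X',\,X'G)$, where
$$a=J'(U_0)\det\Theta_z,\qquad G=\varrho(U_0^2)\det\Theta_z\,(\Theta_z^T\Theta_z)^{-1}.$$
Here $G>0$, $xa<0$ for $x\neq0$, and $a_x<0$ at $x=0$. Extend $a$ and $G>0$ smoothly to all $x\in\mathbb R$, so that they are independent of $x$ for large $x$.

**Lemma 4.** One can choose $X$, smooth functions $\lambda(s)>0$ and $\kappa(s)\ge0$, and $c_0>0$ such that
$$\lambda\mathbf a_0-\tfrac12\partial\mathbf a_0+\kappa\, e_0\otimes e_0\ge2c_0\quad\text{on }\mathbb R\times\overline\Sigma. \tag{3.2}$$
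Moreover, $\kappa=0$ for $s\le L$, and $X',\lambda,\kappa$ are constant near each of $\pm\infty$.

*Proof.* Take $\vartheta\in C_c^\infty((-1,\infty))$ with $0\le\vartheta<1$, such that $\vartheta<\frac12$ for $x<0$ and $\vartheta>\frac12$ on $(0,\ell]$. For $\Lambda>0$ put
$$d(x)=\exp\Big(-\Lambda\int_{-\infty}^x\vartheta\Big),\qquad X'=d(X),\qquad \lambda=\tfrac12\Lambda(1-\vartheta)d .$$
Since $\partial=d\,\partial_x$,
$$2\lambda\mathbf a_0-\partial\mathbf a_0=\operatorname{diag}\big(\Lambda(1-2\vartheta)a-a_x,\ \ d^2(\Lambda G-G_x)\big).$$
On $x\le\ell$, the function $(1-2\vartheta)a$ is nonnegative and vanishes only at $x=0$, where $-a_x>0$. For large $\Lambda$, the first entry is therefore uniformly positive on $x\le\ell$, and so also slightly beyond. The second block is uniformly positive everywhere. Choose $\kappa$ to vanish for $s\le L$ and to be large where the first entry is not already controlled. ∎

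From now on $\epsilon$ is small. Constants do not depend on $\epsilon$ unless we say so.

## 4. The linear problem

**Lemma 5.** There are $\tau,\delta_1,C>0$ with the following property. Let $\|\cdot\|_\omega$ be the norm of $L^2(\mathcal D,\omega\,ds\,dz)$, where $\omega=e^{\tau s}$. Let $\mathbf a$ be symmetric with $\|\mathbf a-\mathbf a_0\|_{C^1}\le\delta_1$. Let $P$ be a gradient field, and suppose that $P,\partial P,f,\partial f$ have finite weighted norms. If $\mathbf aP-f\sim0$ has flux $m$, then
$$\|P\|_\omega+|m|\le C(\|f\|_\omega+\|\partial f\|_\omega).$$

*Proof.* Put $g=f+me_0$ and $F=\mathbf aP-g$. Then $F\sim0$, and $F^0$ has zero mean on each section. Test against $\omega(\partial+\lambda)v$, using cutoffs at both ends. Products of $F^0$ with functions of $s$ alone integrate to zero, so
$$\int\omega F\cdot(\partial+\lambda)P+\int\omega F^0(\lambda'v+\tau P^0+\tau\lambda v)=\int_{s=L}\omega F^0(P^0+\lambda v).$$
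Integrate the term $F\cdot\partial P$ by parts. Let $\|P\|_L$ be the $L^2$ norm on $s=L$. For $\tau\le1$, (3.1) and the trace inequality for $g$ give
$$
\begin{aligned}
&\int\omega(\lambda\mathbf a-\tfrac12\partial\mathbf a)P\cdot P+\int_{s=L}\omega\big(\tfrac12\mathbf aP\cdot P-(\mathbf aP)^0P^0\big)\\
&\qquad\le C(\tau+\epsilon)\|P\|_\omega^2+C\epsilon\|P\|_L^2+C(\|g\|_\omega+\|\partial g\|_\omega)(\|P\|_\omega+\|P\|_L).
\end{aligned}
$$
The boundary form equals $\frac12(\mathbf a''P'\cdot P'-\mathbf a^{00}(P^0)^2)$, where $\mathbf a''$ is the transverse block. It is positive definite because $a<0$ at the exit. The interior form is positive definite by (3.2). Fixing $\tau$ small, we get
$$\|P\|_\omega\le C(\|f\|_\omega+\|\partial f\|_\omega+|m|),$$
with $C$ independent of small $\delta_1$.

The first row of $\mathbf a_0$ vanishes at $s=0$. Hence $|(\mathbf aP)^0|\le C\delta_1|P|$ for $|s|<\delta_1$. Averaging the flux over these sections gives
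$$|m|\le C\delta_1^{1/2}\|P\|_\omega+C\delta_1^{-1/2}\|f\|_\omega .$$
Fix $\delta_1$ small and combine the two bounds. ∎

Let $E^k$ be the space of fields $f=f_\infty+\tilde f$ with $f_\infty\in\mathbb Re_0$ and $\tilde f\in H^k(\mathcal D)$. Set
$$\|f\|_k=|f_\infty|+\|\tilde f\|_{H^k},\qquad \|f\|_{k,+}=\|f\|_k+\|\partial f\|_k .$$
For matrices we use the same notation, with $\mathbf a_\infty$ constant and diagonal. We write $|\mathbf a|_k$ for the $C^k$ norm, so that $|\mathbf a|_k\le C_k\|\mathbf a\|_{k+n}$.

**Proposition 6.** There are $\delta,\epsilon_1>0$ such that the following holds for $\epsilon<\epsilon_1$ and all $k\ge1$. Let $\mathbf a\in\bigcap_jE^j$ be symmetric with $\|\mathbf a-\mathbf a_0\|_{n+2}\le\delta$. If $\|f\|_{k,+}<\infty$, there is a unique gradient field $P\in E^1$ with $\mathbf aP\sim f$. It satisfies
$$\|P\|_0\le C\|f\|_{0,+},\qquad \|P\|_k\le C_k\big(\|f\|_{k,+}+\|\mathbf a\|_{k+n+1}\|f\|_{0,+}\big). \tag{4.1}$$

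*Proof.* Uniqueness follows from Lemma 5. Since $e_0\sim0$, we may assume $f_\infty=0$.

**Step 1: an extended problem.** Extend $f$ and $\mathbf a-\mathbf a_0$ across $s=L$ by Seeley's reflection operator in $s$ [11], which is bounded in all the norms used here. For small $\delta$, (3.2) holds for $\mathbf a$ with lower bound $c_0$, and $|\mathbf a|_2\le C$.

In Steps 1 and 2, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbb R\times\Sigma)$, and $\mathcal G$ is the space of $L^2$ gradient fields. Define
$$Tg(s)=\int_s^\infty e^{-\int_s^t\lambda}g(t)\,dt.$$
Then $(\lambda-\partial)Tg=g$, and $T:H^j(\mathbb R)\to H^{j+1}(\mathbb R)$ is bounded. With $\sigma=2k+1$, define a bounded form on $\mathcal G$ by
$$\mathcal B(P,\hat P)=\langle\mathbf aP,\hat P\rangle+\sigma\langle\kappa(\partial+\lambda)v,\hat v\rangle+\sigma\langle T(\kappa q),\hat q\rangle .$$

Let $\mathsf K_\lambda$ act on both $q$ and $v$ by $\partial+\lambda$. Thus $\mathsf K_\lambda P=(\partial+\lambda)P+\lambda'v\,e_0$. If $P,\partial P\in\mathcal G$, then
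$$\mathcal B(P,\mathsf K_\lambda P)=\langle(\lambda\mathbf a-\tfrac12\partial\mathbf a)P,P\rangle+\langle(\mathbf aP)^0,\lambda'v\rangle+\sigma\int\kappa(P^0+\lambda v)^2 .$$
Bound $\sigma$ below by $1$, and use (3.1) and (3.2). For $\epsilon<\epsilon_1$, with $\epsilon_1$ independent of $k$, this gives
$$\mathcal B(P,\mathsf K_\lambda P)\ge\tfrac12c_0\|P\|^2. \tag{4.2}$$

Let $\mathcal T$ consist of the fields for which $q\in H^\infty(\mathbb R)$ and $v$ is a finite sum of products of a function in $H^\infty(\mathbb R)$ with a mean-zero function in $H^1(\Sigma)$. This space is dense in $\mathcal G$. For $P\in\mathcal T$ put
$$\mathsf K^{(k)}=(-\partial)^k\mathsf K_{\sigma\lambda}\partial^k,\qquad P_j=\partial^jP,\qquad \mathcal R=\sum_{j<k}|\mathbf a|_{k+1-j}\|P_j\| .$$
By (3.1), $\|\partial^jv\|\le C\mathcal R$ for $j\le k$. We compute the three terms of $\mathcal B(P,\mathsf K^{(k)}P)$, up to errors bounded by $C_k\mathcal R(\|P_k\|+\mathcal R)$.

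- The first term is $\langle\partial^k(\mathbf aP),(\partial+\sigma\lambda)P_k\rangle$. Expand $\partial^k(\mathbf aP)=\mathbf aP_k+k(\partial\mathbf a)P_{k-1}+\cdots$ and integrate by parts once against $\partial P_k$. The result is $\langle(\sigma\lambda\mathbf a-(k+\frac12)\partial\mathbf a)P_k,P_k\rangle$.
- The second term is $\sigma\int\kappa(\partial^{k+1}v)^2$.
- The third term is $\sigma\int\kappa(\partial^kq)^2$. Indeed, $y=T(\kappa q)$ satisfies $-\partial y=\kappa q-\lambda y$ and $\|y\|_{H^k}\le C_k\mathcal R$.

Their sum is $\sigma\langle(\lambda\mathbf a-\frac12\partial\mathbf a+\kappa e_0\otimes e_0)P_k,P_k\rangle$. Since $|\mathbf a|_2\le C$, interpolation gives
$$\mathcal R\le C_k\big(\|P_{k-1}\|+|\mathbf a|_{k+1}\|P\|\big).$$
Interpolating $\|P_{k-1}\|$ between $\|P_k\|$ and $\|P\|$, we obtain
$$\mathcal B(P,\mathsf K^{(k)}P)\ge\tfrac12c_0\|P_k\|^2-C_k|\mathbf a|_{k+1}^2\|P\|^2. \tag{4.3}$$

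**Step 2: solving the extended problem.** We use Lions' lemma [8, Ch. III]. Let $\mathcal T$ be a subspace of a Hilbert space $H$. Let $\mathfrak b$ be a bilinear form on $H\times\mathcal T$, continuous in its first argument, with $\mathfrak b(Q,Q)\ge c\|Q\|_H^2$ on $\mathcal T$. Then every $H$-bounded linear functional $l$ on $\mathcal T$ equals $\mathfrak b(P,\cdot)$ for some $P$ with $\|P\|_H\le\|l\|/c$.

Take $\Gamma=C_k'|\mathbf a|_{k+1}^2$ with $C_k'$ large, and put $\mathsf K=\Gamma\mathsf K_\lambda+\mathsf K^{(k)}$. Let $H=\{P\in\mathcal G:P_k\in L^2\}$, with $\|P\|_H^2=\|P_k\|^2+\Gamma\|P\|^2$. By (4.2) and (4.3), the form $\mathcal B(P,\mathsf KQ)$ is coercive. Integration by parts gives
$$|\langle f,\mathsf KQ\rangle|\le C_k\big(\|f\|_{k,+}+\Gamma^{1/2}\|f\|_{0,+}\big)\|Q\|_H .$$
So there is $P\in H$ with $\mathcal B(P,\mathsf KQ)=\langle f,\mathsf KQ\rangle$ for all $Q\in\mathcal T$.

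We claim that $\mathsf K\mathcal T=\mathcal T$. The operator $\mathsf K$ acts on $q$ and $v$ by the scalar operator
$$\mathsf k=\Gamma(\partial+\lambda)+(-\partial)^k(\partial+\sigma\lambda)\partial^k.$$
Its leading coefficient is $\pm1$, and $\langle\mathsf kg,g\rangle\ge c\|g\|^2$. Hence $\|g\|_{H^{2k+1}}\le C\|\mathsf kg\|$. This bound persists as $\lambda$ is deformed linearly to $1$, where the Fourier transform inverts $\mathsf k$. By the method of continuity, $\mathsf k:H^{2k+1}\to L^2$ is bijective. ODE regularity then shows that it is bijective on $H^\infty(\mathbb R)$, which proves the claim.

By density, $\mathcal B(P,\cdot)=\langle f,\cdot\rangle$ on $\mathcal G$. Testing with $\mathsf K_\lambda P$ and using (4.2) gives the first bound below. Lions' lemma gives the second:
$$\|P\|\le C\|f\|_{0,+},\qquad \|\partial^kP\|\le C_k\big(\|f\|_{k,+}+|\mathbf a|_{k+1}\|f\|_{0,+}\big). \tag{4.4}$$

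For $s<L$ we have $\kappa=0$. There $\sigma T(\kappa q)=\mu r(s)$ for a constant $\mu$, where $r=\exp\int_0^s\lambda$. Thus on $\mathcal D$,
$$\mathbf aP\sim f-\mu re_0,\qquad |\mu|\le C_k\|f\|_{0,+}. \tag{4.5}$$

**Step 3: transverse derivatives.** We use the standard Neumann estimate, keeping its Leibniz terms. Suppose $\mathbf G$ is smooth and uniformly positive, and
$$\int_\Sigma(\mathbf G\nabla\phi-g_1)\cdot\nabla w=\int_\Sigma g_2w\qquad\text{for all }w\in H^1(\Sigma).$$
Then, for $l\ge1$,
$$\|\nabla\phi\|_{H^l}\le C_l\Big(\|g_1\|_{H^l}+\|g_2\|_{H^{l-1}}+\sum_{i<l}\|\mathbf G\|_{C^{l-i}}\|\nabla\phi\|_{H^i}\Big).$$
Here $C_l$ depends only on $l$, $\Sigma$ and the ellipticity bounds.

Let $g=f-\mu re_0$ and $F=\mathbf aP-g$. For $j<k$ and almost every $s<L$, (4.5) gives
$$\int_\Sigma\partial^jF'\cdot\nabla_zw=\epsilon\int_\Sigma\partial^{j+1}F^0\,w .$$
Apply the Neumann estimate with $\mathbf G=\mathbf a''$, $\phi=\epsilon^{-1}\partial^jv$ and $j=k-l$. Control the component $P^0$ by $\nabla_zP^0=\epsilon\,\partial P'$. For $N_l=\|\partial^{k-l}P\|_{L^2_sH^l_z}$, this yields
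$$N_l\le C_k\Big(N_{l-1}+\|g\|_k+\sum_{i<k}|\mathbf a|_{k-i}\|P\|_i\Big),\qquad 1\le l\le k .$$
The same argument applies at each lower total order. Induction on the total order, and then on $l$, shows that $P\in H^k(\mathcal D)$. Interpolating the last sum as in Step 1, we get
$$\|P\|_k\le C_k\big(N_0+\|g\|_k+|\mathbf a|_{k+1}\|P\|_0\big).$$
By (4.4) and (4.5), $P$ satisfies (4.1).

**Step 4: adjusting the mass flux.** It remains to remove $\mu$. Apply Steps 1–3 to the datum $-(\mathbf a-\mathbf a_\infty)e_0$, obtaining $P_*$ and $\mu_*$. Since $\mathbf a_\infty e_0\sim0$,
$$\mathbf a(e_0+P_*)+\mu_*re_0\sim0 .$$
This field differs from $\mathbf a_\infty e_0$ by an $L^2$ field, so its flux is $\mathbf a^{00}_\infty\ge c>0$. Lemma 5 then gives $|\mu_*|\ge c'>0$. We also have $\|e_0+P_*\|_0\le C$ and $\|e_0+P_*\|_k\le C_k\|\mathbf a\|_{k+n+1}$.

Therefore $P-(\mu/\mu_*)(e_0+P_*)$ solves the problem. By uniqueness it does not depend on $k$. It satisfies (4.1), where we take $k=1$ for the first bound. ∎

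## 5. A Nash–Moser lemma

The following is a quantitative form of the usual scheme; compare Saint Raymond [9].

Let $\mathcal X_0\supset\mathcal X_1\supset\cdots$ be Banach spaces with increasing norms, and let $\mathcal X_\infty=\bigcap\mathcal X_k$. Let $2\le M_0\le M_1\le\cdots$. Assume there are linear maps $S_\theta:\mathcal X_0\to\mathcal X_\infty$, for $\theta\ge1$, with
$$\|S_\theta Q\|_k\le M_k\theta^{k-j}\|Q\|_j,\qquad \|Q-S_\theta Q\|_j\le M_k\theta^{j-k}\|Q\|_k\qquad(j\le k).$$

**Lemma 7.** Let $p\ge3$ and $9p+6\le K\le\infty$. Let $\mathcal N$ be a $C^2$ map from the ball $\|Z\|_p\le1/M_0$ to a Banach space, with first and second derivatives bounded by $M_0$. Suppose that for each $Z\in\mathcal X_\infty$ in this ball there is $Q$ with
$$\mathcal N'(Z)Q=-\mathcal N(Z),\qquad \|Q\|_0\le M_0\|\mathcal N(Z)\|,\qquad \|Q\|_k\le M_k(1+\|Z\|_{k+p})\quad(k\le K).$$
If $\theta\ge2M_{10p+6}^5$ and $\|\mathcal N(0)\|\le\theta^{-4p-2}$, then $\mathcal N$ has a zero $Z$ that lies in $\mathcal X_k$ whenever $3k\le K$. For such $k$, we have $\|Z\|_k\le2/\theta$ provided $\theta\ge2M_{3k+p}^5$.

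*Proof.* Put $\theta_i=\theta^{(3/2)^i}$, so that $\theta_0\cdots\theta_{i-1}\le\theta_i^2$. Define $Z_0=0$ and $Z_{i+1}=Z_i+D_i$, where $D_i=S_{\theta_i}Q_i$ and $Q_i$ is given by the hypothesis at $Z_i$.

For $k\le K$ and $M=M_{k+p}$, we have $\|D_i\|_{k+p}\le M^2\theta_i^p(1+\|Z_i\|_{k+p})$. Therefore
$$1+\|Z_i\|_{k+p}\le(2M^2)^i\theta_i^{2p},\qquad \|D_i\|_{k+p}\le(2M^2)^{i+1}\theta_i^{3p}. \tag{5.1}$$

Take $k=9p+6$ and let $e_i=\|\mathcal N(Z_i)\|$. Then $(2M^2)^i\le\theta_i^2$ and $\|D_i\|_p\le M^2\theta_i^pe_i$. Taylor's formula gives
$$e_{i+1}\le M_0\|D_i\|_p^2+M_0\|Q_i-D_i\|_p\le\tfrac12\theta_i^{2p+1}e_i^2+\tfrac12\theta_i^{-6p-3}.$$
By induction, $e_i\le\theta_i^{-4p-2}$ and $\|D_i\|_p\le\theta_i^{-3p-1}$. So the iterates stay in the ball and converge in $\mathcal X_p$ to a zero of $\mathcal N$.

Now let $3\le3k\le K$ and $M=M_{3k+p}$. By (5.1), $\|D_i\|_{3k}\le C\theta_i^{3p+3}$ with $C$ independent of $i$. We can take $C=1$ if $\theta\ge2M^5$. Split $D_i=S_tD_i+(D_i-S_tD_i)$ with $t^k=\theta_i^{2p+2}$. This gives $\|D_i\|_k\le M(1+C)\theta_i^{-2}$. Summing over $i$ proves the remaining claims. ∎

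## 6. Proofs of Theorem 1 and Corollary 3

**Local uniqueness.** Let two potential flows $P^{(1)},P^{(2)}$ have velocities within a fixed small $C^1$ distance of $U_0e_0$. The matrix
$$\mathbf a=\int_0^1D\mathcal A\big(tP^{(1)}+(1-t)P^{(2)}\big)\,dt$$
satisfies the hypothesis of Lemma 5, and $\mathbf a(P^{(1)}-P^{(2)})\sim0$. Bounded fields have finite weighted norm, so $P^{(1)}=P^{(2)}$.

**Existence and (a).** Let $\mathcal X_k$ be the space of gradient fields in $E^k$, and let $p=n+2$. An element of $\mathcal X_k$ has the form $(\mu+q)e_0+\nabla_\epsilon v$, with $\mu\in\mathbb R$, $q\in H^k$ and $v\in H^{k+1}$. Applying standard smoothing operators to $q$ and $v$ defines $S_\theta$, with constants $C_k/\epsilon$.

Put $P^N=\mathsf M^Tu^N$. Let $\mathcal N(Z)$ be the class of $\mathcal A(P^N+Z)$ in the Banach space $E^1/\{F\sim0\}$. By §2, $\|\mathcal N(0)\|\le C_N\epsilon^{2N+2}$.

For $\epsilon$ small and $Z$ in a fixed small ball of $\mathcal X_p$, the matrix $\mathbf a=D\mathcal A(P^N+Z)$ satisfies $\|\mathbf a-\mathbf a_0\|_{n+2}\le\delta$. Moser's composition estimate gives
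$$\|\mathbf a\|_k+\|\mathcal A(P^N+Z)\|_k\le C_{k,N}(1+\|Z\|_k).$$
The solution in Proposition 6 depends only on the class of $f$. So the hypotheses of Lemma 7 hold with $K=\infty$ and $M_k=C_{k,N}/\epsilon$.

Given an integer $j\ge6$, take $\theta=\epsilon^{-j}$ and $2N+2>j(4p+2)$. For small $\epsilon$, we obtain a solution $P^N+Z\in\bigcap_kE^k$. For each $k$, it satisfies $\|Z\|_k\le2\epsilon^j$ once $\epsilon$ is small enough.

The choice $j=6$ defines $P_\epsilon$ and $u_\epsilon$. By local uniqueness, every other choice gives the same flow for small $\epsilon$. Since $j$ is arbitrary, (a) follows. Membership in $\bigcap_kE^k$ gives smoothness and the uniform limit at $-\infty$.

By (a), in every $C^k$,
$$
|u_\epsilon|=U_0+\epsilon^2\Big(U_1+\partial_xw_0+\frac{|\nabla_yw_0|^2}{2U_0}\Big)+O(\epsilon^4),\qquad u_\epsilon'=\epsilon U_0\nabla_yh+O(\epsilon^3). \tag{6.1}
$$
Thus the Mach number has positive $s$-derivative near $s=0$ and is bounded away from $1$ elsewhere. Also $u_\epsilon\cdot\nabla|u_\epsilon|=U_0U_0'+O(\epsilon^2)$. Hence $u_\epsilon$ is an accelerating Meyer flow. For fixed $\epsilon$, so is every flow whose velocity and density are sufficiently $C^1$-close to those of $u_\epsilon$.

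**Proof of (b).** Consider flows as in (b), with $D$ fixed and $\epsilon\to0$. They satisfy
$$\operatorname{div}_y(\rho u')=-\epsilon\,\partial_x(\rho u^0),\qquad u'\cdot\nu=\epsilon Vu^0,\qquad \nabla_yu^0=\epsilon\,\partial_xu' .$$
On each section, $u'$ is the gradient of a mean-zero function. Testing the first equation with this function gives $\|u'\|_{L^2(\Sigma_x)}=O(\epsilon)$. Together with the third equation and the $C^2$ bound, this gives $u=U(x)e_0+o(1)$ uniformly, where $U$ is the sectional mean of $u^0$.

The mass flux $m>0$ therefore equals $A(x)J(U(x))+o(1)$ for every $x$. Evaluating at $x=0$ gives $m\le A(0)J_*+o(1)$. A sonic point exists by continuity, and evaluating there gives $m\ge A(0)J_*-o(1)$.

It follows that $U>0$ and $|\Psi(U)|=|\Psi(U_0)|+o(1)$. For each fixed small $x_0>0$, the function $\Psi(U)$ thus eventually has constant sign on $x\le-x_0$ and on $x\ge x_0$. The hypotheses at $x=-1$ and $x=\ell$ determine these signs. So $u\to U_0e_0$ uniformly, and by interpolation in $C^1$. Local uniqueness finishes the proof.

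**Proof of (c).** Fix $\epsilon$. Define $\tilde{\mathcal A}$ from $\tilde\Theta$, using the same $X$. Apply Lemma 7 as above to the class of $\tilde{\mathcal A}(P_\epsilon+Z)$.

All the constants $M_k$ are finite. The constant $M_{10p+6}$ depends on at most $k_0(n)$ derivatives of $\tilde\Theta$, so it stays bounded as $\tilde\Theta\to\Theta$ in $C^{k_0}$. In this limit $\|\mathcal N(0)\|\to0$, so we may let $\theta\to\infty$. We obtain smooth solutions with $\|Z\|_{n+2}\to0$. ∎

**Proof of Corollary 3.** We have $\rho u^0=J(|u|)\sqrt{1-|u'|^2/|u|^2}$. At $x=0$, (1.3) and (6.1) give the first formula.

If $V=0$ at the throat, then $h(0,\cdot)=0$, $\partial_xw_0(0,\cdot)=c_*W$ and $\operatorname{av}W=0$. Moreover,
$$I_1=J'(U_0)(U_1+\partial_xw_0)+U_0\varrho'(U_0^2)|\nabla_yw_0|^2,$$
and the last term is $O(x^2)$. Hence $m_1=0$. Dividing $\int_{\Sigma_x}I_1=0$ by $x$ and letting $x\to0$ gives $U_1(0)=0$.

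For $x=O(\epsilon^2)$, (6.1) now reads
$$|u|/c_*=1+\alpha x+\epsilon^2W+O(\epsilon^4),\qquad u'=O(\epsilon^3).$$
This gives the formulas for $C_d$ and for the sonic surface. On that surface, the physical gradient of $|u|$ is
$$c_*\big(\alpha+O(\epsilon^2),\ \epsilon\nabla W+O(\epsilon^3)\big).$$
It is not parallel to $u$ where $|\nabla W|\ge C\epsilon^2$.

Finally, let $\Sigma_x=\{|y|<f(x)\}$ with $f(0)=1$. Then $W=\frac12f''(0)\big(|y|^2-\frac{n-1}{n+1}\big)$ and $R^{-1}=\epsilon^2f''(0)$. The average of $W^2$ is $f''(0)^2/45$ for $n=2$ and $f''(0)^2/48$ for $n=3$. This gives Hall's coefficients. ∎

## 7. Proof of Theorem 2

Fix $\epsilon$ and $\beta$. Constants may now depend on both, but not on $\eta$. The exceptions are bounds written $O(\epsilon)$ or $O(\epsilon^2)$, whose constants depend only on the nozzle and $\gamma$.

**Step 1: Clebsch variables.** Let $s_1=X^{-1}(-1)$ and $\mathcal D_1=(s_1-1,L)\times\Sigma$. Let $\zeta(s)$ be smooth, equal to $0$ for $s\le s_1-\frac12$ and to $1$ for $s\ge s_1$.

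The unknowns are a gradient field $P$ on $\mathcal D$ and maps $b,t:\mathcal D_1\to\mathbb R^n$, with components indexed by $0,\dots,n-1$. Put
$$u=\mathsf M^{-T}\Big(P+\eta\zeta\sum_jb_j\nabla_\epsilon t_j\Big),\qquad \rho=\varrho(|u|^2-2\eta\zeta b_0),\qquad F=\rho\det\mathsf M\;\mathsf M^{-1}u .$$
Define $\mathsf EF$ by extending the wall trace $(F'\cdot\nu)\nu$ constantly along the normals of $\partial\Sigma$, with a fixed cutoff. The operator $\mathsf E$ is bounded from $H^{j+1}$ to $H^j$, and $\mathsf EF=0$ if $F\sim0$. The vector field
$$Y=\partial+\frac{\zeta}{\epsilon F^0}\,(F'-\mathsf EF)\cdot\nabla_z$$
is always tangent to the wall. We will solve
$$
F\sim0,\qquad Yb=0,\qquad Yt=(X'/u^0)e_0,\qquad b|_{s_1}=\beta,\qquad t|_{s_1}=(0,\epsilon z). \tag{7.1}
$$

Suppose (7.1) holds. For $s\ge s_1$ we then have $u\cdot\nabla=(u^0/X')Y$. So $u\cdot\nabla t_0=1$, and all other components of $b$ and $t$ are constant on streamlines. The velocity one-form is $u^\flat=d\varphi+\eta\sum b_j\,dt_j$, and $B=\eta b_0$. Therefore
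$$\iota_u\,du^\flat=-\eta\,db_0=-dB.$$
This is the momentum equation, so (1.1) holds for $x\ge-1$, with the stated inlet data. If $\eta\ne0$ and $\nabla\beta_0$ vanishes nowhere, then $dB$ vanishes nowhere. The same is then true of the vorticity $du^\flat$.

For $\eta=0$, (7.1) has a smooth solution, consisting of $P_\epsilon$ and the solutions of the transport equations. Let $Z$ be the deviation from this solution. We measure it in $\mathcal X_j$, now the product of the gradient fields in $E^j$ with $H^j(\mathcal D_1)^{2n}$.

Let $\mathcal N(Z)$ be the residual of (7.1), regarded as an element of
$$\big(E^2/\{F\sim0\}\big)\times H^2(\mathcal D_1)^{2n}\times H^2(\Sigma)^{2n}.$$
Take $p=2n+8$ and $K=\max(9p+6,\,3(k+n+1))$. On a small ball of $\mathcal X_p$, the map $\mathcal N$ has bounded first and second derivatives. Also $\|\mathcal N(0)\|\le C|\eta|$. It remains to solve the linearized equation.

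**Step 2: linearization.** Let $Z$ be smooth. For a variation $(\dot P,\dot b,\dot t)$, set
$$\xi=(\dot b,\dot t),\qquad Q=\dot P+\eta\nabla_\epsilon(\zeta\,b\cdot\dot t).$$
Then $Q$ is a gradient field, and
$$\mathsf M^T\dot u=Q+\eta\sum_j\big(\zeta\dot b_j\nabla_\epsilon t_j-\dot t_j\nabla_\epsilon(\zeta b_j)\big).$$
This expression contains no derivatives of $\xi$. Hence $\dot F=\mathbf aQ+\eta\mathbf c_1\xi$, where $\mathbf a$ is symmetric and $\mathbf c_1=0$ for $s\le s_1-\frac12$.

The first linearized equation is $\dot F\sim f$. It implies $\mathsf E\dot F=\mathsf Ef$, so the only nonlocal term in the variation of $Y$ is known. The linearized system thus becomes
$$
\mathbf aQ\sim f-\eta\mathbf c_1\xi,\qquad Y\xi=\mathbf c_2Q+\eta\mathbf c_3\xi+g,\qquad \xi|_{s_1}=\xi_1. \tag{7.2}
$$
Here $g$ is the given transport datum plus a term $\mathbf c_4\mathsf Ef$. All coefficients are smooth functions of position, $P$, $\mathsf EF$, and $b,t$ with their first derivatives.

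**Step 3: straightening $Y$.** For $Z=0$ and $\eta=0$, the transverse part of $Y$ is
$$\zeta X'\,\Theta_z^{-1}\big(\epsilon^{-1}u_\epsilon'/u_\epsilon^0-\Theta_x\big).$$
By (2.2) and (6.1), it is $O(\epsilon^2)$ in $C^{n+3}$. Also $\|\mathbf a-\mathbf a_0\|_{n+2}=O(\epsilon)$. Both bounds persist if $\eta$ and the ball are small enough, depending on $\epsilon$ and $\beta$.

The flow of $Y$ defines a diffeomorphism $(s,z)\mapsto(s,\chi(s,z))$ of $\mathcal D$. It is the identity for $s\le s_1-\frac12$ and is $O(\epsilon^2)$-close to the identity in $C^{n+3}$.

Pull back (7.2), treating $Q$ as a covector and $f$ as a vector density. This preserves gradient fields and the relation $\sim$, and it turns $Y$ into $\partial$. It replaces $\mathbf a$ by
$$\det\mathsf N\;\mathsf N^{-1}\,\mathbf a(s,\chi)\,\mathsf N^{-T},\qquad \mathsf N=\begin{pmatrix}1&0\\ \epsilon\chi_s&\chi_z\end{pmatrix}.$$
This matrix is still $O(\epsilon)$-close to $\mathbf a_0$ in $E^{n+2}$. So Proposition 6 applies, after decreasing $\epsilon_0$ independently of $k$ and $\beta$.

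Put $\Gamma_j=1+\|Z\|_{j+p-1}$, and note that $\Gamma_1\le2$. The tame estimates for flows and compositions read
$$|\chi|_j\le C_j(1+|Y|_j),\qquad \|w\circ\chi\|_{H^j}\le C_j\big(\|w\|_{H^j}+|\chi|_j\|w\|_{H^1}\big),$$
and likewise for the inverse map. They show that the new coefficients obey
$$\|\mathbf a\|_{j+n+1}+\sum_i|\mathbf c_i|_{j+1}\le C_j\Gamma_j.$$

**Step 4: solving (7.2).** Work in the straightened coordinates. Given $\xi$, solve $\mathbf aQ\sim f-\eta\mathbf c_1\xi$ by Proposition 6, and set
$$\hat\xi=\xi_1+\int_{s_1}^s(\mathbf c_2Q+\eta\mathbf c_3\xi+g)\,ds' .$$
For $j\ge1$, use the norm $[\xi]_j=\|\xi\|_{j,+}+\Gamma_j\|\xi\|_{0,+}$. When the data $f,g,\xi_1$ vanish, (4.1) and the product estimate give
$$\|Q\|_j+\Gamma_j\|Q\|_0\le C_j|\eta|\,[\xi]_j .$$
Integration in $s$ regains the derivative lost in (4.1):
$$[\hat\xi]_j\le C_j\big(\|Q\|_j+\Gamma_j\|Q\|_0+|\eta|\,[\xi]_j\big)\le C_j|\eta|\,[\xi]_j .$$
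For small $\eta$, the affine map $\xi\mapsto\hat\xi$ is therefore a contraction for every $1\le j\le K+1$. Its fixed point solves (7.2), depends on $f$ only through its class, and satisfies
$$\|Q\|_j+\|\xi\|_j\le C_j\Big(\|f\|_{j+1}+\|g\|_j+\|\xi_1\|_{H^j}+\Gamma_j\big(\|f\|_1+\|g\|_0+\|\xi_1\|_{L^2}\big)\Big).$$

Now undo the straightening and recover $\dot P=Q-\eta\nabla_\epsilon(\zeta\,b\cdot\dot t)$. This costs one derivative of $\xi$. For the datum $-\mathcal N(Z)$, the last estimate gives
$$\|(\dot P,\xi)\|_0\le C\|\mathcal N(Z)\|,\qquad \|(\dot P,\xi)\|_j\le C_j(1+\|Z\|_{j+p})\quad(j\le K).$$

Lemma 7 now applies, with constants independent of $\eta$ and with $\theta=(C|\eta|)^{-1/(4p+2)}$. It yields a solution of (7.1) with $\|Z\|_{k+n+1}\to0$ as $\eta\to0$. The velocity and density thus converge in $C^k$ to those of $u_\epsilon$. By the remark after (6.1), the flow is an accelerating Meyer flow for small $\eta$. ∎

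## References

1. L. Bers, *Mathematical Aspects of Subsonic and Transonic Gas Dynamics*, Wiley, 1958.
2. K. O. Friedrichs, Symmetric positive linear differential equations, *Comm. Pure Appl. Math.* 11 (1958).
3. I. M. Hall, Transonic flow in two-dimensional and axially-symmetric nozzles, *Quart. J. Mech. Appl. Math.* 15 (1962).
4. R. S. Hamilton, The inverse function theorem of Nash and Moser, *Bull. Amer. Math. Soc.* 7 (1982).
5. J. R. Kliegel and V. Quan, *Convergent-Divergent Nozzle Flows*, TRW report 02874-6002-R000, 1966.
6. A. G. Kuz'min, Solvability of a boundary value problem for transonic flow in a nozzle, *Z. Anal. Anwendungen* 19 (2000), 729–746.
7. A. G. Kuz'min, *Boundary Value Problems for Transonic Flow*, Wiley, 2002.
8. J.-L. Lions, *Équations différentielles opérationnelles et problèmes aux limites*, Springer, 1961.
9. X. Saint Raymond, A simple Nash–Moser implicit function theorem, *Enseign. Math.* 35 (1989).
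10. R. Sauer, *General Characteristics of the Flow through Nozzles at Near Critical Speeds*, NACA TM 1147, 1947.
11. R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, *Proc. Amer. Math. Soc.* 15 (1964).
12. C. Wang and Z. Xin, Smooth transonic flows in de Laval nozzles, arXiv:1304.2473.
13. S. Weng and Z. Xin, Smooth transonic flows with nonzero vorticity to a quasi two dimensional steady Euler flow model, arXiv:2309.07468.
14. S. Weng and Z. Xin, Some three dimensional smooth transonic flows for the steady Euler equations with an external force, arXiv:2404.18110.
15. S. Weng and W. Yang, Three-dimensional smooth transonic spiral flows with nontrivial vorticity in annular cylinders, arXiv:2612.12721.
16. S. Weng and Y. Zhou, Smooth axisymmetric transonic irrotational flows to the steady Euler equations with an external force, arXiv:2401.05029.
17. H. Yuan and Y. He, Transonic potential flows in a convergent–divergent approximate nozzle, arXiv:0802.2324.
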